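\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\gauss}[2]{{#1\brack #2}}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Ex}[Th]{Example}

\renewcommand{\labelenumi}{\rm(\alph{enumi})}

\title{Nonnegative sums in Johnson and Grassmann graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parindent0ex
\parskip2ex
\maketitle

\begin{abstract}
Manickam, Mikl\'os and Singhi conjectured that $n\ge 4k$ real numbers with nonnegative sum have at least $\binom{n-1}{k-1}$ nonnegative $k$-sums. We prove this for all $k\ge100$, and for every $k$ when $n\ge 5k$, so that only finitely many pairs $(n,k)$ remain. We also prove the analogue for vector spaces over every finite field in the optimal range $n\ge 2k$.
\end{abstract}

\section{Introduction}

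Let $\Gamma$ be a distance regular graph and let $f$ be an eigenvector for its second largest eigenvalue. The entries of $f$ add up to zero, and one can ask how few of them can be nonnegative. For the Johnson graph $J(n,k)$, such an eigenvector comes from weights $x_1,\dots,x_n$ with sum zero, and its entry at a $k$-set $S$ is $x(S):=\sum_{i\in S}x_i$. We call $S$ \textsl{nonnegative} if $x(S)\ge0$ and \textsl{negative} otherwise. The \textsl{star} of a point $i$ is the family of all $k$-sets that contain $i$.

The question goes back to work of Bier and Manickam \cite{BM} on distribution invariants. In 1988, Manickam and Mikl\'os \cite{MM} and Manickam and Singhi \cite{MS} conjectured that for $n\ge4k$ the nonnegative $k$-sets are at least as numerous as the members of a star. After work of Tyomkyn \cite{Tyomkyn}, this was proved for $n\ge33k^2$ by Alon, Huang and Sudakov \cite{AHS}, for $n\ge8k^2$ by Chowdhury, Sarkis and Shahriari \cite{CSS}, and for $n\ge10^{46}k$ by Pokrovskiy \cite{Pokrovskiy}. Hartke and Stolee \cite{HS} verified the conjecture for $k\le7$ by computer. A proof was announced in \cite{Blinovsky}, but to our knowledge the conjecture is still regarded as open and the bounds just listed are the best established ones.

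\begin{Th}\label{Main}
Let $x_1,\dots,x_n$ be real numbers with nonnegative sum, and suppose that
\begin{enumerate}
\item $n\ge5k$, or
\item $n\ge4k$ and $k\ge100$.
\end{enumerate}
Then there are at least $\binom{n-1}{k-1}$ nonnegative $k$-sets. If the inequality for $n$ is strict, then this bound is attained only when the nonnegative $k$-sets form a star.
\end{Th}

This falls short of the full conjecture by finitely many cases. In view of \cite{HS}, every pair that remains undecided satisfies $8\le k\le99$ and $4k<n<5k$.

For the Grassmann graph, the weights sit on the points (the $1$-dimensional subspaces) of $\mathbb F_q^n$, and the weight of a subspace is the sum of the weights of its points. The analogous bound was conjectured for $n\ge4k$ in \cite{MS}. It was proved for $n\ge3k$ in \cite{CSS} and by Huang and Sudakov \cite{HuangSudakov}. Ihringer \cite{Ihringer} reached $n\ge2k$ when $q$ is large in terms of $k$. We settle this problem for all fields. The bound is false for $k<n<2k$.

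\begin{Th}\label{MainV}
Let $q$ be a prime power and $n\ge2k$. Give the points of $\mathbb F_q^n$ real weights with nonnegative sum. Then at least $\gauss{n-1}{k-1}$ subspaces of dimension $k$ have nonnegative weight. For $n>2k$, equality holds only when these are the $k$-spaces on one point.
\end{Th}

Our argument resembles the method by which De Winter and Metsch \cite{DWM} bound the size of intriguing sets of planes. They use the orthogonality of eigenspaces to find out how their set meets the planes on a point. Then they argue that either all planes on a line belong to the set, or one of them does not, and counting the neighbours of that plane limits what the line can carry. We apply two analogous steps to the positive and negative parts of an eigenvector. Either the star of a point consists of nonnegative sets and we are done, or it has negative members, and averaging over their neighbours bounds the weight of the point (Lemmas \ref{local} and \ref{localV}). Orthogonality lets us add up these local bounds.

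For sets we need two ideas from the literature. Lemma \ref{LO} adapts to the Johnson graph the argument of Lata{\l}a and Oleszkiewicz \cite{LaOl} for the Khintchine--Kahane inequality. The passage from $n-k$ to $n$ in Lemma \ref{recursion} is a quantitative form of a known reduction, see \cite{Chowdhury}.

We write $\gauss nk$ for the number of $k$-spaces of $\mathbb F_q^n$ and put $[n]:=\gauss n1$. The symbols $\E$ and $\Var$ refer to the uniform distribution, and $z^\pm:=\max\{\pm z,0\}$. Both theorems are obvious for $k=1$, so we assume that $k\ge2$. Subtracting the mean from all weights creates no new nonnegative sets, so we may also assume that the weights have sum zero.

Section 2 contains the extremal examples and Section 3 the tools for the Johnson graph. Parts (a) and (b) of Theorem \ref{Main} are proved in Sections 4 and 5. Section 6, which is independent of these, proves Theorem \ref{MainV}.

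\section{Examples}

The following examples are well known.

\begin{Ex}\label{star}
Give one point the weight $n-1$ and all other points the weight $-1$. The nonnegative $k$-sets form a star. In the same way, the weights $[n]-1$ and $-1$ show that the bound in Theorem \ref{MainV} is attained.
\end{Ex}

\begin{Ex}\label{three}
Let $n=3k+1$ and $k\ge3$. Give three points the weight $2-3k$ and all others the weight $3$. There are only $\binom{3k-2}{k}<\binom{n-1}{k-1}$ nonnegative $k$-sets.
\end{Ex}

\begin{Ex}
Give the points of a hyperplane $H$ of $\mathbb F_q^n$ the weight $q^{n-1}$ and all other points the weight $-[n-1]$. For $k<n$ the nonnegative $k$-spaces are those in $H$. Their number $\gauss{n-1}{k}$ equals $\gauss{n-1}{k-1}$ when $n=2k$ and is smaller when $n<2k$.
\end{Ex}

\section{General remarks on eigenvectors of the Johnson graph}

Let $I$ be a set of $N\ge2k$ points. We consider real functions on the $k$-subsets of $I$, with inner product $\langle\varphi,\psi\rangle=\E(\varphi\psi)$. The following facts can be found in \cite[Section 9.1]{BCN} and \cite[Chapter 6]{GM}. The Laplacian $L$ of $J(N,k)$ has eigenspaces $V_0,\dots,V_k$ with eigenvalues $\theta_j=j(N+1-j)$. The space $V_0$ consists of the constants, and $V_1$ of the functions $S\mapsto\sum_{i\in S}a_i$ with $\sum_{i\in I} a_i=0$. If $K\varphi(S)$ denotes the mean of $\varphi$ over the $k$-sets disjoint from $S$, then $K$ acts on $V_j$ as the scalar
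\begin{equation}\label{Kneser}
(-1)^j\prod_{i=0}^{j-1}\frac{k-i}{N-k-i}.
\end{equation}

Let $\varphi_j$ be the component of $\varphi$ in $V_j$, and write $\varphi_1(S)=\sum_{i\in S}\widehat\varphi_i$ with $\sum_{i\in I}\widehat\varphi_i=0$. We put
\[
C(\varphi,\psi):=-\langle\varphi_1,\psi_1\rangle,\qquad
B(\varphi,\psi):=\sum_{j\ge3}(\theta_j-\theta_2)\langle\varphi_j,\psi_j\rangle,\qquad
\kappa_N:=\frac{k(N-k)}{N(N-1)}.
\]
The form $B$ is positive semidefinite.

\begin{Le}\label{stars}
\begin{enumerate}
\item $\E(\varphi\mid i\in S)=\E\varphi+\frac{N-k}{N-1}\widehat\varphi_i$ and $\E(\varphi\mid i\notin S)=\E\varphi-\frac{k}{N-1}\widehat\varphi_i$.
\item For $i\ne j$, the difference $\widehat\varphi_i-\widehat\varphi_j$ is the mean of $\varphi(R\cup\{i\})-\varphi(R\cup\{j\})$ over the $(k-1)$-subsets $R$ of $I\setminus\{i,j\}$.
\item $\langle\varphi_1,\psi_1\rangle=\kappa_N\sum_i\widehat\varphi_i\widehat\psi_i$.
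\end{enumerate}
\end{Le}
\begin{proof}
(a) The characteristic vector of a star lies in $V_0+V_1$, so it is orthogonal to $\varphi_j$ for $j\ge2$. The mean of $\varphi_1$ is $\widehat\varphi_i-\frac{k-1}{N-1}\widehat\varphi_i$ on the star of $i$ and $-\frac k{N-1}\widehat\varphi_i$ on its complement.

(b) Subtract the first formula of (a) for $j$ from the one for $i$. The sets containing both points cancel, and the remaining sets make up a proportion $\frac{N-k}{N-1}$ of each star.

(c) We have $\langle\varphi_1,\psi_1\rangle=\frac kN\sum_i\widehat\varphi_i\,\E(\psi_1\mid i\in S)$. Now use (a).
\end{proof}

\begin{Le}\label{LO}
Let $\varphi,\psi\ge0$ and $\varphi\psi=0$.
\begin{enumerate}
\item $(N-2)C(\varphi,\psi)+B(\varphi,\psi)\le2(N-1)\,\E\varphi\,\E\psi$.
\item If $\varphi-\psi\in V_0+V_1$, then $C(\varphi,\psi)\le\frac{2(N-1)}{N-2}\E\varphi\,\E\psi$ and $B(\psi,\psi)\le N\,\E\varphi\,\E\psi$.
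\end{enumerate}
\end{Le}
\begin{proof}
(a) The off-diagonal entries of $L$ are not positive and the supports of $\varphi$ and $\psi$ are disjoint. Hence $\langle\varphi,(L-\theta_2)\psi\rangle\le0$. Expand this along the eigenspaces, using $\theta_1=N$ and $\theta_2=2(N-1)$.

(b) Here $\varphi_j=\psi_j$ for $j\ge2$. Thus $B(\varphi,\psi)=B(\psi,\psi)\ge0$, and $\langle\varphi,\psi\rangle=0$ gives $C(\varphi,\psi)\ge\E\varphi\,\E\psi$. Both statements now follow from (a).
\end{proof}

For a function $\varphi$ on the $(k-1)$-subsets of $I$ and a $k$-set $S$, let $U\varphi(S)$ be the mean of $\varphi$ over the $(k-1)$-subsets of $S$.

\begin{Le}\label{lift}
We have $\E U\varphi=\E\varphi$, $\widehat{U\varphi}=\frac{k-1}k\widehat\varphi$, $B(U\varphi,U\varphi)\le B(\varphi,\varphi)$ and
\[
\Var U\varphi\le\frac{(k-1)(N-k)}{k(N-k+1)}\Var\varphi.
\]
\end{Le}
\begin{proof}
Both $U^*U$ and $UU^*$ equal $1-L/(k(N-k+1))$, where $L$ is the Laplacian of $J(N,k-1)$ and $J(N,k)$ respectively. Hence $U$ maps $V_j$ to $V_j$ and multiplies squared norms there by $1-\theta_j/(k(N-k+1))$. This gives the two inequalities. The two equations follow by applying $U$ to $\varphi_0$ and $\varphi_1$.
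\end{proof}

{\bf Notation}. We fix $k$. For $n\ge k$, let $(1-\delta(n))\binom{n-1}{k-1}$ be the smallest possible number of nonnegative $k$-sets for $n$ weights with nonnegative sum. By Example \ref{star} we have $0\le\delta(n)\le1$.

Until the end of Section 5, let $n\ge2k$ and consider weights on $\Omega=\{1,\dots,n\}$ with sum zero. The case that all weights vanish is trivial, so we may assume that the largest weight is $x_1=1$. Put $\Omega':=\Omega\setminus\{1\}$, $m:=n-1$ and $p:=k/n$. Let
\begin{itemize}
\item $\mu$ be the proportion of nonnegative sets among the $k$-subsets of $\Omega$,
\item $\alpha$ be the proportion of negative sets in the star of $1$,
\item $\beta$ be the proportion of nonnegative sets among the $k$-subsets of $\Omega'$.
\end{itemize}
Then
\begin{equation}\label{mu}
\mu=p(1-\alpha)+(1-p)\beta.
\end{equation}
Applying the transposition $(1\,i)$, we see that the proportion of negative sets in the star of any point $i$ is at least $\alpha$. If $\alpha=0$, then the star of $1$ consists of nonnegative sets. So both conclusions of Theorem \ref{Main} hold for $n$ once we have excluded the situation
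\begin{equation}\label{bad}
\alpha>0\quad\text{and}\quad\mu\le p.
\end{equation}

\begin{Le}\label{recursion}
\begin{enumerate}
\item If $k$ divides $n$, then $\delta(n)=0$.
\item $\mu\ge p\,(1-\alpha\,\delta(n-k))$.
\end{enumerate}
\end{Le}
\begin{proof}
(a) Every partition of $\Omega$ into $k$-sets has a nonnegative member. Average over all partitions.

(b) Let $S$ be a negative set in the star of $1$. Its complement has positive weight, so a proportion of at least $(1-\delta(n-k))\frac k{n-k}$ of the $k$-sets disjoint from $S$ is nonnegative. Averaging over the star gives $\beta\ge\alpha(1-\delta(n-k))\frac k{n-k}$. Now use (\ref{mu}).
\end{proof}

Part (b) can make $\delta$ small, but it cannot make a positive $\delta$ vanish. The next lemma will do that.

\begin{Le}\label{spectral}
Suppose that (\ref{bad}) holds and that $r:=k/(m-k)\le\frac13$. Then
\[
1-\delta(n-k)\le\Phi(r,\alpha):=\Big(1+\frac{r-r^2}2\Big)\alpha+\frac{1+r}2\sqrt{r(1-\alpha)(1-r\alpha)}.
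\]
The function $\Phi$ increases in both variables on $[0,\frac13]\times[0,0.55]$.
\end{Le}
\begin{proof}
We work on $I=\Omega'$. Put $\rho:=k/(n-k)$. By (\ref{mu}) and (\ref{bad}) we have $\beta\le\rho\alpha$. Let $a$ be the characteristic function of the $(k-1)$-sets $T$ with $1+x(T)<0$, and $b$ that of the nonnegative $k$-sets. If $T\subset S$, then $x(S)\le1+x(T)$. Hence $\langle Ua,b\rangle=0$. The number $\langle Ua,Kb\rangle$ is the mean of $a(T)b(S)$ over all disjoint pairs $(T,S)$. By the proof of Lemma \ref{recursion} it is at least $\rho\alpha(1-\delta(n-k))$.

By (\ref{Kneser}), the eigenvalues of $K$ on $V_0^\perp$ lie in $[-r,r^2]$. Put $\lambda:=(r-r^2)/2$. Then $K+\lambda$ has norm at most $r(1+r)/2$ on $V_0^\perp$, and therefore
\[
\rho\alpha(1-\delta(n-k))\le\langle Ua,(K+\lambda)b\rangle\le(1+\lambda)\alpha\beta+\frac{r(1+r)}2\sqrt{\Var Ua\cdot\Var b}.
\]
We have $\Var b=\beta(1-\beta)\le\rho\alpha(1-\rho\alpha)$, and Lemma \ref{lift} gives $\Var Ua\le(1-\frac1k)\frac\rho r\alpha(1-\alpha)$. As $r-\rho=r\rho/k\le\frac1{9k}$, we also have $(1-\frac1k)(1-\rho\alpha)\le1-r\alpha$. Substituting these bounds and dividing by $\rho\alpha$ proves the inequality.

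Monotonicity in $r$ holds because $r-r^2$ and $r(1-r\alpha)$ increase. On the given range the derivative with respect to $\alpha$ is at least $1$ for the first term of $\Phi$ and at least $-\frac12$ for the second.
\end{proof}

\section{The case $n\ge5k$}

In this section and the next, $f$ is the function $S\mapsto x(S)$ on the $k$-subsets of $\Omega$, and
\[
\varepsilon:=\E f^+=\E f^-,\qquad Q:=\E\big((f^+)^2\big)>0,\qquad d_i:=-\widehat{f^-}_i=x_i-\widehat{f^+}_i.
\]
The Cauchy--Schwarz inequality, Lemma \ref{stars}(c) and Lemma \ref{LO}(b) give
\begin{equation}\label{basic}
\varepsilon^2\le\mu Q,\qquad\kappa_n\sum_i\widehat{f^+}_i\,x_i=Q,\qquad\kappa_n\sum_i\widehat{f^+}_i\,d_i\le\frac{2(n-1)}{n-2}\,\varepsilon^2.
\end{equation}

\begin{Le}\label{alpha1}
If $4\mu\le\frac{n-2}{n-1}$, then $\alpha\le p+2(1-p)\mu$.
\end{Le}
\begin{proof}
Put $c:=\widehat{f^+}$, $t:=\frac{k-1}{n-1}$ and $a:=\frac{\alpha-t}{1-t}$. Consider distinct points $i,j$ with $x_i\ge x_j$. A proportion $t$ of the sets in the star of $i$ contain $j$. So among the sets that contain $i$ and not $j$, the negative ones have proportion at least $a$. Lemma \ref{stars}(b) now shows that $d_i-d_j\ge a(x_i-x_j)$ and $c_i-c_j\ge0$. Hence
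\[
n\sum_ic_id_i=\sum_{i<j}(c_i-c_j)(d_i-d_j)\ge a\sum_{i<j}(c_i-c_j)(x_i-x_j)=an\sum_ic_ix_i.
\]
By (\ref{basic}) it follows that $a\le\frac{2(n-1)}{n-2}\mu$, that is,
\[
\alpha\le\frac{k-1}{n-1}+\frac{2(n-k)}{n-2}\mu=p+2(1-p)\mu+(1-p)\Big(\frac{4\mu}{n-2}-\frac1{n-1}\Big).\qedhere
\]
\end{proof}

Since $k\ge2$, the hypothesis of this lemma holds if $\mu\le\frac16$, and also if $n\ge3k$ and $\mu\le\frac15$. This covers all its applications below.

\begin{Le}\label{delta1}
We have $\delta(n)\le\frac23$ for $n\ge2k$, $\delta(n)\le\frac25$ for $n\ge3k$, and $\delta(n)\le0.22$ for $n\ge4k$.
\end{Le}
\begin{proof}
In each case we assume the contrary, bound $\alpha$ by Lemma \ref{alpha1}, and obtain a contradiction from Lemma \ref{recursion}(b).

If $n\ge2k$ and $\mu<p/3$, then $\alpha<p+\frac23p(1-p)\le\frac23$, so $\mu\ge p(1-\alpha)>p/3$.

If $n\ge3k$ and $\mu<\frac35p$, then $\alpha<p+\frac65p(1-p)\le\frac35$, so $\mu\ge p(1-\frac23\alpha)>\frac35p$.

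If $n\ge4k$ and $\mu<0.78p$, then $\alpha<p+1.56\,p(1-p)\le0.5425$, so $\mu\ge p(1-\frac25\alpha)>0.78p$.
\end{proof}

Now suppose that $n>5k$ and that (\ref{bad}) holds. Then $r\le\frac14$, and Lemma \ref{alpha1} gives $\alpha\le p+2p(1-p)\le0.52$. Lemmas \ref{delta1} and \ref{spectral} yield
\[
0.78\le\Phi(\tfrac14,0.52)=0.56875+0.625\sqrt{0.1044}<0.771,
\]
a contradiction. The case $n=5k$ is covered by Lemma \ref{recursion}(a). This proves part (a) of Theorem \ref{Main}.

\section{The case $n\ge4k$}

Throughout this section we assume that $k\ge100$. In order to use Lemma \ref{spectral} with $r=\frac13$, we need the bounds $\delta(n-k)\le0.24$ and $\alpha\le\frac49$. For these we have to improve Lemma \ref{alpha1} twice.

In the first two lemmas, $I$ is $\Omega$ or $\Omega'$ and $N:=|I|$. We let $g$ be the function $S\mapsto x(S)^+$ on the $k$-subsets of $I$, and put $e:=\E g$ and $c:=\widehat g$.

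\begin{Le}\label{local}
For $i\in I$ let $\pi_i$ and $\pi_i'$ be the proportions of nonnegative sets among the $k$-subsets of $I$ that do and do not contain $i$, respectively.
\begin{enumerate}
\item If $x_i\ge x_j$, then $0\le c_i-c_j\le x_i-x_j$.
\item $c_i\ge\pi_i'x_i-e/k$.
\item If $I=\Omega$, then $c_i\le\pi_ix_i+\varepsilon/(n-k)$.
\end{enumerate}
\end{Le}
\begin{proof}
Part (a) follows from Lemma \ref{stars}(b). For the other parts we use that
\[
g(S')-g(S)\ge\begin{cases}x(S')-x(S)&\text{if $S$ is nonnegative,}\\0&\text{otherwise.}\end{cases}
\]

(b) Choose $S\not\ni i$ at random, and obtain $S'$ by replacing a random point $j\in S$ by $i$. Then $S'$ is uniform in the star of $i$, and for given $S$ the mean of $x_j$ is $x(S)/k$. Taking means and using Lemma \ref{stars}(a), we find
\[
\frac N{N-1}c_i\ge\pi_i'x_i-\frac1k\E(g\mid i\notin S)=\pi_i'x_i-\frac ek+\frac{c_i}{N-1}.
\]

(c) Choose $S\ni i$ at random, and obtain $S'$ by replacing $i$ by a random point $j\notin S$. Now the mean of $x_j$ is $-x(S)/(n-k)$, and we find
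\[
-\frac n{n-1}c_i\ge-\pi_ix_i-\frac1{n-k}\E(g\mid i\in S)=-\pi_ix_i-\frac\varepsilon{n-k}-\frac{c_i}{n-1}.\qedhere
\]
\end{proof}

\begin{Le}\label{pivot}
Let $0\le a\le\alpha$ and $\Delta>0$ satisfy $a+\Delta\le1-\frac\mu{1-p}$. Put $Z:=\frac{\varepsilon}{1-p}$. Then
\[
a\sum_{i\in I}c_ix_i\le\sum_{i\in I}c_id_i+\frac{NZ^2}{4\Delta k^2}+\frac{eZ}k.
\]
\end{Le}
\begin{proof}
For $i\in\Omega$ put $y_i:=d_i-ax_i+\varepsilon/(n-k)$. We first apply Lemma \ref{local} on $\Omega$, where $1-\pi_i\ge\alpha$ and $\pi_i'\le\mu/(1-p)$. As $\varepsilon/k+\varepsilon/(n-k)=Z/k$, parts (c) and (b) give
\[
y_i\ge0\ \text{ if }x_i\ge0,\qquad y_i\le Z/k-\Delta|x_i|\ \text{ if }x_i<0.
\]
We have $\sum_{i\in\Omega}y_i=Z$. Since $f^-\ge0$, Lemma \ref{stars}(a) shows that $d_1\le\frac{n-1}{n-k}\varepsilon$, so $0\le y_1\le Z$. Hence $0\le\sum_{i\in I}y_i\le Z$ for both choices of $I$.

Now we apply Lemma \ref{local} on $I$. Put $c_*:=\min\{c_i+x_i^-\mid i\in I\}$. Part (b) gives $c_*\ge-e/k$. If $x_i\ge0$, then $c_i\ge c_*$ and thus $(c_i-c_*)y_i\ge0$. If $x_i<0$, then part (a) shows that $c_i\le c_j+x_j^-$ for all $j\in I$. Thus $0\le c_*-c_i\le|x_i|$, and
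\[
(c_i-c_*)y_i\ge-|x_i|\,(Z/k-\Delta|x_i|)^+\ge-\frac{Z^2}{4\Delta k^2}.
\]
Using $\sum_{i\in I}c_i=0$, we conclude that
\[
\sum_{i\in I}c_i(d_i-ax_i)=\sum_{i\in I}(c_i-c_*)y_i+c_*\sum_{i\in I}y_i\ge-\frac{NZ^2}{4\Delta k^2}-\frac{eZ}k.\qedhere
\]
\end{proof}

\begin{Le}\label{alpha2}
If $n>2k$ and $\big(2.16+\frac1{1-p}\big)\mu<0.965$, then $\alpha\le2.16\mu$.
\end{Le}
\begin{proof}
Apply Lemma \ref{pivot} with $I=\Omega$, $\Delta=0.035$ and $a=\min\{\alpha,\,0.965-\frac\mu{1-p}\}$. After multiplication by $\kappa_n$, (\ref{basic}) gives
\[
aQ\le\Big(\frac{2(n-1)}{n-2}+\frac{n^2}{4\Delta k(n-k)(n-1)}+\frac1{n-1}\Big)\mu Q.
\]
As $k\ge100$ and $n>2k$, the bracket is at most $2+\frac2{199}+\frac{2.01}{14}+\frac1{200}<2.16$. Thus $a\le2.16\mu$. The hypothesis now forces $a=\alpha$.
\end{proof}

The second improvement comes from taking $I=\Omega'$.

\begin{Le}\label{alpha3}
Let $3k<n\le5k$ and put $s:=k/m$. Suppose that $\frac49\le\alpha\le0.55$ and $\beta\le\alpha/3$, and that $D$ is a number with
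\[
0.027\le D\le\Big(1-\frac\mu{1-p}-\alpha\Big)\frac{\alpha-s}\alpha.
\]
Then $\beta>0$ and
\[
\frac{\alpha-s}{(1-s)\beta}+\frac s{1-s}\le2.02+\frac1{397D}.
\]
\end{Le}
\begin{proof}
Note that $\frac15<s\le\frac13$. On $\Omega'$ we consider the functions $v(S):=x(S)$ on $k$-sets and $u(T):=1+x(T)$ on $(k-1)$-sets. Then $\E v=-s$ and $\E u\le1$. As above, $g=v^+$, $e=\E g$ and $c=\widehat g$. Thus $\E v^-=e+s$. Put $\eta:=\E u^-$.

Step 1. We bound $e$ from below. Let $S=T\cup\{j\}$, where $T$ is a random $(k-1)$-set and $j$ is a random point of $\Omega'\setminus T$. For given $T$ the mean of $x_j$ is $-u(T)/(n-k)$. If $u(T)<0$, then $v^-(S)=u^-(T)+1-x_j$. Hence $e+s\ge\alpha+(1-\frac1{n-k})\eta$. As $n-k\ge201$, we can write
\begin{equation}\label{t}
e=\alpha-s+t\quad\text{with}\quad0\le\eta\le1.005\,t.
\end{equation}
In particular $e\ge\frac19+t$, and so $\beta>0$.

Step 2. We bound $\sum c_id_i$ from above. Put
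\[
w:=Uu^-,\qquad b:=(1-s)v^-+sw,\qquad Z':=\frac{\E b}{1-s}=e+s+\frac s{1-s}\eta.
\]
If $v(S)>0$, then $u(T)>0$ for all $(k-1)$-sets $T\subset S$. Hence $gb=0$. Lemmas \ref{lift} and \ref{LO}(b) give $B(w,w)\le B(u^-,u^-)\le m\eta(\eta+1)$. Since $B(g,v^-)=B(g,g)$ and $B$ is positive semidefinite,
\[
B(g,b)=(1-s)B(g,g)+sB(g,w)\ge-\frac{s^2B(w,w)}{4(1-s)}\ge-\frac{m\,\eta(\eta+1)}{24}.
\]
Therefore Lemma \ref{LO}(a) shows that
\begin{equation}\label{Cgb}
(m-2)C(g,b)\le2(m-1)(1-s)eZ'+\frac{m\,\eta(\eta+1)}{24}.
\end{equation}
For distinct $i,j\in\Omega'$ we apply Lemma \ref{stars}(b) to $f^-$ and distinguish whether or not $1\in R$. With Lemma \ref{lift} this gives
\[
d_j-d_i=\frac{m-k}{m-1}\big(\widehat{v^-}_i-\widehat{v^-}_j\big)+\frac{k-1}{m-1}\big(\widehat{u^-}_i-\widehat{u^-}_j\big)=\frac m{m-1}\big(\widehat b_i-\widehat b_j\big).
\]
As the $c_i$ have sum zero, it follows that $\kappa_m\sum_{i\in\Omega'}c_id_i=\frac m{m-1}C(g,b)$.

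Step 3. We apply Lemma \ref{pivot} with $I=\Omega'$, $a=\alpha$ and $\Delta=1-\frac\mu{1-p}-\alpha$. Here $Z=e+s+\frac k{n-k}\eta\le Z'$ and $\kappa_m=k(1-s)/(m-1)$. Moreover
\[
\kappa_m\sum_{i\in\Omega'}c_ix_i=\langle g,v+s\rangle=\E(g^2)+se\ge\frac{e^2}\beta+se.
\]
Put $M:=m/(m-2)\le\frac{150}{149}$. Using (\ref{Cgb}) and dividing by $e$, we obtain
\begin{equation}\label{key}
\alpha\Big(\frac e\beta+s\Big)\le M\Big(2+\frac1m+\frac{Z'}{4\Delta ke}\Big)(1-s)Z'+M^2\,\frac{\eta(\eta+1)}{24e}.
\end{equation}

Step 4. We eliminate $t$ by means of (\ref{t}). We have $Z'\le\alpha+1.51t$ and $\frac\alpha{\alpha-s}\ge\frac{0.55}{0.35}>1.51$, so $Z'/e\le\frac{\alpha}{\alpha-s}$. Hence the factor in front of $(1-s)Z'$ in (\ref{key}) is at most
\[
M\Big(2+\frac1{300}+\frac1{400D}\Big)\le A:=2.02+\frac1{397D}<2.12.
\]
Also $(1-s)Z'\le(1-s)\alpha+1.005t$. Since $\eta+1\le9e$, the last term of (\ref{key}) is at most $0.39t$. Thus
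\[
\alpha\Big(\frac{\alpha-s}\beta+s\Big)+\frac\alpha\beta\,t\le A(1-s)\alpha+(1.005A+0.39)\,t.
\]
As $\alpha/\beta\ge3>1.005A+0.39$ and $t\ge0$, the terms with $t$ can be dropped. Division by $(1-s)\alpha$ completes the proof.
\end{proof}

When we apply this lemma, we use that $(\xi-\alpha)(\alpha-\zeta)/\alpha$ is a concave function of $\alpha$ for $\xi,\zeta>0$. Its minimum on $[\frac49,0.55]$ is thus attained at an endpoint. On this interval we find
\begin{equation}\label{D}
(0.62-\alpha)\frac{\alpha-\frac13}\alpha\ge0.027\qquad\text{and}\qquad\Big(\frac23-\alpha\Big)\frac{\alpha-\frac14}\alpha\ge0.063.
\end{equation}

\begin{Le}\label{delta2}
\begin{enumerate}
\item If $n>2k$, then $\delta(n)\le0.54$.
\item If $3k<n\le4k$, then $\delta(n)\le0.24$.
\end{enumerate}
\end{Le}
\begin{proof}
(a) Assume that $\mu<0.46p$, so that $\mu<0.23$. As $4.16\cdot0.23<0.965$, Lemma \ref{alpha2} gives $\alpha<\frac12$. Then $\mu\ge p(1-\alpha)>p/2$, a contradiction.

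(b) Assume that $\mu<0.76p$. Part (a) and Lemma \ref{recursion}(b) give $\alpha>0.24/0.54=\frac49$. As $\mu<0.254$ and $3.66\cdot0.254<0.965$, Lemma \ref{alpha2} gives $\alpha\le0.55$. We have $\frac14<s\le\frac13$, and (\ref{mu}) shows that
\[
\beta\le\frac p{1-p}(\alpha-0.24)\le\frac s{1-s}(\alpha-0.24)\le\frac\alpha3.
\]
Since $\frac\mu{1-p}\le0.38$, we can take $D=0.027$ in Lemma \ref{alpha3} by (\ref{D}). This yields
\[
\frac{\alpha-s}{s(\alpha-0.24)}+\frac s{1-s}<2.12.
\]
The left hand side increases with $\alpha$, because $s>0.24$. So it is at least $\frac{225}{46}\big(\frac4{9s}-1\big)+\frac s{1-s}$. This expression decreases with $s$, and its value at $s=\frac13$ is $\frac{49}{23}>2.13$, a contradiction.
\end{proof}

We can now prove part (b) of Theorem \ref{Main}. By part (a) and Lemma \ref{recursion}(a), we may assume that $4k<n\le5k$. Suppose that (\ref{bad}) holds. Then $r\le\frac13$ and $s\le\frac14$, and Lemma \ref{alpha2} gives $\alpha\le0.55$. We have
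\[
\Phi(\tfrac13,\tfrac49)=\frac{40+2\sqrt{115}}{81}<0.76,
\]
so Lemmas \ref{spectral} and \ref{delta2}(b) imply that $\alpha>\frac49$. From (\ref{mu}) we get $\beta\le\frac s{1-s}\alpha\le\alpha/3$. Since $\frac\mu{1-p}\le\frac13$, we can take $D=0.063$ in Lemma \ref{alpha3} by (\ref{D}). This yields
\[
\frac1s-\frac1\alpha+\frac s{1-s}\le2.06.
\]
The left hand side increases with $\alpha$ and decreases with $s$, so it is at least $4-\frac94+\frac13>2.08$. This contradiction finishes the proof of Theorem \ref{Main}.

\section{The case of vector spaces}

In this section $x(S)$ denotes the weight of a subspace $S$ of $\mathbb F_q^n$, the total weight is zero, and $Y$ is the set of nonnegative $k$-spaces. The \textsl{pencil} of a point is the set of the $R:=\gauss{n-1}{k-1}$ subspaces of dimension $k$ on it. A pencil contains a proportion $p:=[k]/[n]$ of all $k$-spaces.

If $n=2k$, then there is a spread of $k$-spaces. Each of its images under ${\rm GL}(n,q)$ has a member in $Y$, and averaging gives $|Y|\ge R$. From now on we assume that $n>2k$, that $|Y|\le R$, and that $Y$ is not a pencil. We have to derive a contradiction.

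Let $\pi(P)$ be the proportion of the pencil of $P$ that lies in $Y$. Then $\pi(P)<1$ for all points $P$. Let $\varepsilon$ be the mean of $x(S)^+$ over all $k$-spaces $S$. It is also the mean of $x(S)^-$, and so $\varepsilon>0$. The first lemma uses a partition due to Beutelspacher \cite{Beutelspacher}; arguments of this kind also appear in \cite{CSS,Ihringer}.

\begin{Le}\label{partition}
For every point $P$ we have
\[
1-\pi(P)\ge\frac{q^{(k-1)(n-k)}}R>\prod_{i=1}^{k-1}(1-q^{-i})>\frac27.
\]
\end{Le}
\begin{proof}
Take a negative $k$-space $S$ on $P$. The mean weight of the $(n-k)$-spaces on $S$ is a positive multiple of $x(S)$, so one of them, say $W$, has negative weight. Identify $W$ with $\mathbb F_{q^{n-k}}$ and a complement of $W$ with a $k$-dimensional subspace $F$ of this field. The graphs of the maps $z\mapsto az$ from $F$ to $W$, where $a\in\mathbb F_{q^{n-k}}$, are $q^{n-k}$ subspaces of dimension $k$ that partition the points outside $W$. Every such partition has a member in $Y$.

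The stabilizer of $W$ is transitive on the $q^{k(n-k)}$ complements of $W$. By averaging, at least $q^{(k-1)(n-k)}$ of them lie in $Y$. None of them contains $P$, and $|Y|\le R$. This gives the first inequality. The second follows from $R=\prod_{i=1}^{k-1}(q^{n-k+i}-1)/(q^i-1)$, and the third from $\prod_{i\ge1}(1-2^{-i})>0.288$.
\end{proof}

\begin{Le}\label{localV}
For every point $P$, the weight $x(P)$ and the mean of $x(S)^+$ over the pencil of $P$ are both at most
\[
\frac{q\varepsilon}{(1-p)(1-\pi(P))}.
\]
\end{Le}
\begin{proof}
Let $g$ and $h$ be the means of $x(S)^+$ and $x(S)^-$ over the pencil of $P$. The mean of $x(S)$ over the pencil is $g-h=\big(1-\frac{[k-1]}{[n-1]}\big)x(P)$.

For a $k$-space $S$ on $P$, choose at random a complement $T$ of $P$ in $S$ and then a $k$-space $S'\ne S$ on $T$. Each point of $S$ other than $P$ lies in $S'$ with probability $1/q$, and each point outside $S$ with probability $1/(q[n-k])$. Hence
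\[
x(P)-\Big(1-\frac1{[n-k]}\Big)x(S)=-q\,\E\big(x(S')\mid S\big)\le q\,\E\big(x(S')^-\mid S\big).
\]
If $S$ is uniform in the pencil, then $S'$ is uniform among the $k$-spaces not on $P$, where $x(S')^-$ has mean $(\varepsilon-ph)/(1-p)$. Summing over the negative members $S$ of the pencil and dividing by $R$ gives
\[
(1-\pi(P))\,x(P)+\Big(1-\frac1{[n-k]}+\frac{qp}{1-p}\Big)h\le\frac{q\varepsilon}{1-p}.
\]
Since $\frac{qp}{1-p}=\frac{[k]}{q^{k-1}[n-k]}\ge\frac1{[n-k]}$, the coefficient of $h$ is at least $1$. Therefore $x(P)+h$ is at most the bound in the statement. This proves the claim for $x(P)$. If $x(P)\ge0$, then $g\le x(P)+h$, and the claim for $g$ follows as well.

If $x(P)<0$, we apply the last displayed inequality to the weights $-x$. Its derivation did not use any assumption on $Y$. Now $g$ takes the place of $h$ and the first term is nonnegative. Hence $g\le q\varepsilon/(1-p)$.
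\end{proof}

Choose a point $P_0$ for which $\pi_0:=\pi(P_0)$ is maximal. Let $Y'$ consist of the members of $Y$ that do not contain $P_0$, and let $\pi'(P)$ be the proportion of the pencil of $P$ that lies in $Y'$. Then $|Y'|\le(1-\pi_0)R$, and hence $\sum_P\pi'(P)\le[k](1-\pi_0)$.

\begin{Le}\label{count}
We have
\begin{equation}\label{countV}\t­ag{$*$}
\frac{q^{k-1}[n-k]}{[k]}\le\sum_P\frac{\pi'(P)}{1-\pi(P)}+\frac1{1-\pi_0}\le[k]+\frac1{1-\pi_0}.
\end{equation}
\end{Le}
\begin{proof}
Split the sum of $x(S)$ over $Y$ into the sum over $Y'$ and the sum over the members on $P_0$. This gives $\varepsilon/p=\sum_P\pi'(P)x(P)+g$, where $g$ is the mean of $x(S)^+$ over the pencil of $P_0$. Now apply Lemma \ref{localV} and divide by $q\varepsilon/(1-p)$. The second inequality follows from $\pi(P)\le\pi_0$.
\end{proof}

By Lemma \ref{partition}, the right hand side in Lemma \ref{count} is less than $[k]+\frac72$. The left hand side exceeds $q^{n-k-1}$, which is at least $[k]+5$ if $q\ge3$ or $n\ge2k+2$. Hence $q=2$ and $n=2k+1$.

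In this case the left hand side is $2^k+2^{k-1}/(2^k-1)>[k]+\frac32$, so $\pi_0>\frac13$. Put $\sigma:=\sum_P\pi'(P)\pi(P)$. As $\frac1{1-\pi}=1+\frac\pi{1-\pi}$, Lemma \ref{count} gives
\begin{equation}\label{last}
[k]+\frac32<\frac{2^{k-1}[k+1]}{[k]}\le[k](1-\pi_0)+\frac{\sigma+1}{1-\pi_0}.
\end{equation}

Case 1. Suppose that $k\ge3$. Two distinct points lie in $\lambda R$ subspaces of dimension $k$, where $\lambda:=[k-1]/[n-1]$. So the Gram matrix of the pencils is $R((1-\lambda)I+\lambda J)$. Its eigenvalues and $|Y|\le R$ show that
\[
\sum_P\pi(P)^2\le1-\lambda+\lambda[k]=1+\frac{2(2^{k-1}-1)^2}{2^{2k}-1}<\frac32.
\]
Since $\pi'\le\pi$ and $\pi'(P_0)=0$, it follows that $\sigma<\frac32-\pi_0^2$. Thus (\ref{last}) implies that $G(\pi_0)<0$ for the concave polynomial
\[
G(z):=[k]z(1-z)+z^2-\tfrac32z-1.
\]
By Lemma \ref{partition} we have $\pi_0<\frac58$ for $k=3$ and $\pi_0<\frac57$ for $k\ge4$. But $G(\frac13)\ge\frac16$ for $k\ge3$, $G(\frac58)=\frac3{32}$ for $k=3$, and $G(\frac57)\ge\frac32$ for $k\ge4$. This is a contradiction.

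Case 2. Suppose that $k=2$. Then $R=15$, and Lemma \ref{partition} leaves only $\pi_0=\frac6{15}$ and $\pi_0=\frac7{15}$. A line of $Y'$ has three points and shares at most one of them with each other line of $Y$. Hence $\sigma\le17|Y'|/225\le\frac{17}{15}(1-\pi_0)$, and (\ref{last}) gives
\[
\frac{14}3\le3(1-\pi_0)+\frac{17}{15}+\frac1{1-\pi_0}.
\]
For both values of $\pi_0$ the right hand side is less than $4.61$. This contradiction finishes the proof of Theorem \ref{MainV}.

\section{Final Comments}

The hypothesis $k\ge100$ serves only to control the terms of order $1/k$ in Section 5. There is little room to spare, since the last step compares $2.06$ with $2.08$. We end with three questions.

\begin{itemize}
\item Can Lemma \ref{pivot} be sharpened enough to cover the remaining pairs, which have $8\le k\le99$ and $4k<n<5k$?
\item What is the smallest constant $c$ such that $\delta(n)=0$ for all large $k$ and all $n\ge ck$? Example \ref{three} and Theorem \ref{Main} show that $3\le c\le4$.
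\item How few nonnegative entries can an eigenvector for the second largest eigenvalue have in a dual polar graph whose polar space has no spread?
\end{itemize}

\end{document}
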